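# RANDOMLY GROWING BRAID ON FOUR STRANDS AND ITS RETURN PROBABILITY

Claude

*Autonomous unpublished manuscript*

Consider a random walk $(X_n)_n$ on the braid group $B_4$ whose step distribution is symmetric, finitely supported and generating. We prove the local limit theorem $\mathbb P(X_n=1)\sim C\rho^n n^{-2}$. On $B_4$ quotiented by its center, and on every finite index subgroup of the mapping class group of the five-punctured sphere, the return probability is equivalent to $C\rho^n n^{-3/2}$. These groups are not relatively hyperbolic. On five or more strands, the same asymptotics are reduced to a single operator inequality.

**1. Introduction.** Let $N$ strands hang side by side. At each instant, pick two adjacent strands at random and cross them, a fair coin deciding which one passes in front. After $n$ steps the strands form a random element $X_n$ of the braid group
$$B_N=\langle \sigma_1,\dots,\sigma_{N-1}\mid \sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1},\ \sigma_i\sigma_j=\sigma_j\sigma_i \text{ for } |i-j|\ge2\rangle .$$
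The model comes from the physics of polymers [23, 24] and raises two basic questions. How fast do the strands get entangled? And how likely is it that they are not entangled at all, that is, that $X_n=1$?

For three strands, Mairesse and Mathéus [21] answered the first question by describing the harmonic measure with a finite automaton. The second question is also accessible: Aggarwal, Elder and Rechnitzer [1] show that the cogrowth series of $B_3$ is D-finite and not algebraic. These results rest on the fact that $B_3$ is virtually free modulo its center. As pointed out in [21], the method does not survive the passage to four strands.

For $N\ge4$, the property of rapid decay [6] places $\mathbb P(X_{2n}=1)$ between $c\rho^{2n}n^{-s}$ and $\rho^{2n}$ for some $s$, where $\rho<1$ is the spectral radius; see [12]. To our knowledge, the polynomial correction had not been determined for any $N\ge4$. In this paper we determine it for $N=4$. For every symmetric, finitely supported and generating step distribution,
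$$\mathbb P(X_n=1)\sim C\rho^n\,n^{-2}\tag{1}$$
along the multiples of the period. In particular, (1) holds along the even integers for the model above. The exponent splits as $2=3/2+1/2$. The term $3/2$ is the exponent of $B_4/Z$, where $Z=\langle\Delta^2\rangle$ is the center. The term $1/2$ comes from the number of full twists $\Delta^2$, which obeys a Gaussian local limit law. The precise statements are Theorems 4.1 and 4.2.

The group $B_4/Z$ has finite index in the mapping class group of the five-punctured sphere. It contains many overlapping copies of $\mathbb Z\times F_2$, and the main difficulty is to show that they do not dominate the returns of the walk. The steps are as follows.

(A) Prove the inequality of rapid decay on $B_4/Z$ with the exponent $2$, which is that of $\mathbb Z\times F_2$.

(B) Cut the group elements into blocks at their long pseudo-Anosov segments, called *gates*. Show that the Green function at the spectral radius is square summable on the blocks.

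(C) Show that if the Green operator has norm $M$ on the blocks, then it decays on them at the scale $\sqrt M$. Together with (A) and (B), this gives $M=o(M)$ unless $M$ stays bounded.

(D) Factor the Green function through the gates. This yields an automaton as in [21], whose weights are now Hilbert–Schmidt operators. Its Perron eigenvector governs the spectrum of the walk near $\rho$.

Four strands are needed only for (A), and for its use in (C). We do not settle the case $N\ge5$; see Theorem 4.4 and Section 5.

Local limit theorems on infinite groups are surveyed in [28]. The exponent $3/2$ was obtained by Lalley [20] on free groups, by Gouëzel and L†alley [18] on cocompact Fuchsian groups, by Gouëzel [17] on hyperbolic groups, and by Dussaule [14] for spectrally nondegenerate walks on relatively hyperbolic groups. None of these results applies to $B_4/Z$, which is not relatively hyperbolic [5]. Other exponents occur on $\mathbb Z^d\star\mathbb Z^d$ for $d\ge5$ (Cartwright [10]), whereas virtually abelian parabolic subgroups of rank at most four cause no degeneracy (Dussaule and Gekhtman [15]). Step (C) is a counterpart of this last fact.

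Several ideas are borrowed. The differential equation for the Green function comes from [18]. The concatenation argument in (B) and the use of barriers come from [17]. The weighted estimates are those of Agmon [2]. Step (A) refines the centroid method of Behrstock and Minsky [6]; rapid decay for $B_4$ was also proved in [3]. Unlike [17, 18], we use no Ancona inequality.

**2. Preliminaries.** Let $S$ be the sphere with $N+1\ge5$ punctures, and let $\Gamma$ be a finite index subgroup of the mapping class group $\mathrm{Mod}(S)$. The group $B_N/Z$ is an example. Let $\mu$ be a symmetric probability on $\Gamma$ with finite generating support. Paths, neighbors, the length $|x|$ and the distance $d(x,y)=|x^{-1}y|$ refer to the Cayley graph defined by $\operatorname{supp}\mu$. The letters $C,c$ denote positive constants which may change from line to line. We write $x\approx y$ if $d(x,y)\le C$.

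A function $f$ on $\Gamma$ is identified with the invariant kernel $f(x,y)=f(x^{-1}y)$ and with the corresponding operator on $\ell^2(\Gamma)$. Its operator norm is $\|f\|$, and $\|f\|_2$ is its norm in $\ell^2(\Gamma)$. The symbol $/\Gamma$ under a sum indicates a sum over orbits. For nonnegative kernels,
$$T(f_1,f_2,f_3):=\sum_{(x_1,x_2,x_3)/\Gamma}f_1(x_1,x_2)f_2(x_2,x_3)f_3(x_3,x_1)\le\|f_1\|\,\|f_2\|_2\|f_3\|_2,\tag{2}$$
and $\|f_1\|$ is the best constant.

A *domain* is $S$, an essential annulus, or an essential subsurface other than a pair of pants. Each domain $U$ has a hyperbolic curve graph $\mathcal C(U)$ and a coarsely Lipschitz projection $\pi_U:\mathrm{Mod}(S)\to\mathcal C(U)$, defined through a base marking. We write $d_U$ for the distance between projections. A curve *cuts* $U$ if it has a projection to $\mathcal C(U)$. Every curve cuts $S$. We use the following results.

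(F1) [22] For $L$ large, $1+d(x,y)$ is comparable to $1+\sum_U[d_U(x,y)]_L$, where $[a]_L=a\mathbf 1_{\{a\ge L\}}$. Any two elements are joined by a path whose image in $\mathcal C(S)$ stays within bounded distance of a geodesic between its ends.

(F2) [4, 22] If $U\subsetneq U'$ and a geodesic from $\pi_{U'}(x)$ to $\pi_{U'}(y)$ stays at distance at least $3$ from $\partial U$, then $d_U(x,y)\le C$. If $U$ and $U'$ overlap, then $\min(d_U(x,\partial U'),d_{U'}(x,\partial U))\le C$.

(F3) [6] There is a coarsely Lipschitz *centroid* $m(x,y,w)\in\mathrm{Mod}(S)$ whose projection to every $\mathcal C(U)$ is within bounded distance of the three sides of the projected triangle. Moreover, for some $s$,
$$\|f\|\le C\,\|(1+|\cdot|)^sf\|_2 .\tag{3}$$

(F4) [26] For every $l$, any set of curves whose cardinality exceeds a constant depending on $l$ contains three curves which cut a common domain $U$ and are pairwise at distance more than $l$ in $\mathcal C(U)$.

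Say that $w$ is *between* $x$ and $y$ if, for every $U$, the point $\pi_U(w)$ is within bounded distance of a geodesic from $\pi_U(x)$ to $\pi_U(y)$. By hyperbolicity and (F1),
$$\begin{aligned}&w\text{ between }x,y\ \Longrightarrow\ m(x,y,w)\approx w,\\ &w\text{ between }x,y\text{ and between }x',y\ \Longrightarrow\ m(x,x',y)\approx m(x,x',w).\end{aligned}\tag{4}$$

The group $\Gamma$ acts acylindrically on $\mathcal C(S)$ [9] and has no nontrivial finite normal subgroup. Hence it contains a pseudo-Anosov element $g$ such that $E=\langle g\rangle$ is a maximal elementary subgroup [13, Section 6]. The cosets $xE$ are called *axes*. Each axis is a copy of $\mathbb Z$, ordered by right multiplication by $g$.

The closest point projections between axes, taken in $\mathcal C(S)$, satisfy the axioms of [7]. By [8, Theorem 4.1], a bounded equivariant modification of them satisfies the strong projection axioms. Keeping the first point of each projection, we obtain equivariant maps $\pi_Y:\Gamma\to Y$, one for each axis $Y$, and a constant $\theta\ge1$ with the following properties. We write $d_Y$ for the distance in $Y\simeq\mathbb Z$ between projections.

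(P1) The map $\pi_Y$ is the identity on $Y$ and is constant on any other axis. It is within bounded distance of the closest point projection in $\mathcal C(S)$.

(P2) If $Y\ne W$ are axes and $d_Y(x,W)>\theta$, then $\pi_W(x)=\pi_W(Y)$.

(P3) For given $x,y$, only finitely many axes satisfy $d_Y(x,y)>\theta$. None does if $x$ and $y$ are neighbors.

The exact equality in (P2) is what makes step (D) possible.

**3. The braid group on four strands.** Only Section 3.1 requires $N=4$.

3.1. *Rapid decay with exponent two.*

PROPOSITION 3.1. *Let $N=4$. If $f$ is supported in the ball of radius $\ell\ge1$, then $\|f\|\le C\ell^2\|f\|_2$.*

PROOF. We may take $\Gamma=\mathrm{Mod}(S)$, which acts transitively on curves. Each curve $c$ bounds a four-holed sphere $S_c$, and the proper domains are these spheres and the annuli. The domains not cut by $c$ are $S_c$, the annulus about $c$, and the annuli about the curves in $S_c$.

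Call $c$ *good* for $(x,y)$ if it lies within $C_0$ of a geodesic from $\pi_S(x)$ to $\pi_S(y)$, and if $\min(d_U(x,c),d_U(y,c))\le C_0$ for every proper domain $U$ cut by $c$.

*Step 1. If $C_0$ is large, any triangle $(x_1,x_2,x_3)$ has a curve which is good for its three sides.* Let $m$ be the centroid. Fix a large $L$, and call a proper domain $U$ *busy* if $d_U(m,x_i)\ge L$ for at least two indices $i$. If no domain is busy, a base curve of the marking of $m$ is suitable. Otherwise, let $U$ be a busy four-holed sphere if there is one, and a busy annulus if not. Let $c$ be the curve which defines $U$.

Consider a domain $U'$ cut by $c$. It contains $U$ or overlaps it. By (F2), the projection of $c$ to $\mathcal C(U')$ is close to two of the geodesics $[m,x_i]$, hence close to $m$. It remains to see that, for $U'$ proper, at most one of the numbers $d_{U'}(m,x_i)$ is large.

If $U'$ contains $U$, it is a four-holed sphere and $U$ is an annulus, so $U'$ is not busy. Suppose that $U'$ overlaps $U$ and that $d_{U'}(m,x_i)$ and $d_{U'}(m,x_j)$ are both large. By (F2), $x_i$ and $x_j$ are close to $\partial U'$ in $\mathcal C(U)$. They are then close to each other, hence to $m$. For $L$ large, this contradicts the fact that $U$ is busy.

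*Step 2. Counting good curves.* By (F4), a ball of fixed radius in $\mathcal C(S)$ contains a bounded number of good curves for $(x,y)$. So there are at most $C(1+d_S(x,y))$ good curves. Also, for each domain, only a bounded number of good curves fail to cut it. Let $\ell_c(x,y)$ be the sum of $[d_U(x,y)]_L$ over the domains not cut by $c$. By (F1),
$$\sum_{c\text{ good for }(x,y)}(1+\ell_c(x,y))\le C(1+d(x,y)).\tag{5}$$

*Step 3. Reduction to a stabilizer.* Let $H$ be the stabilizer of a curve $c_0$. It is undistorted and virtually $\mathbb Z\times F_2$. Haagerup's inequality [19] gives a factor $s^{3/2}$ on $F_2$, and Cauchy–Schwarz gives a factor $s^{1/2}$ on $\mathbb Z$. So a function on $H$ supported in the ball of radius $s$ has operator norm at most $Cs^2$ times its $\ell^2$ norm.

The group $H$ acts coboundedly on the pairs formed by a marking of $S_{c_0}$ and a twisting coordinate about $c_0$. Hence there is an $H$-equivariant map $\varpi:\Gamma\to H$ with $d_U(x,\varpi(x))\le C$ for all $U$ not cut by $c_0$. By (F1), $d(\varpi(x),\varpi(y))\le C(1+\ell_{c_0}(x,y))$.

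Let $f_1,f_2,f_3\ge0$ be supported in the ball of radius $\ell$. Take $u,v\in\varpi^{-1}(1)$, $k\in H$ and a power of two $s$. Set $f^{s}_{i,uv}(k)=f_i(u,kv)$ if $c_0$ is good for $(u,kv)$ and $s\le1+|k|<2s$, and set it to $0$ otherwise. These functions vanish unless $s\le C\ell$, and (5) gives
$$\sum_{u,v}\|f^s_{i,uv}\|_2^2\le C(\ell/s)\,\|f_i\|_2^2 .$$
By Step 1, $T(f_1,f_2,f_3)$ is at most the sum, over $H$-orbits, of the weights of the triangles for whose three sides $c_0$ is good. Apply the bound on $H$ to the side with the smallest $s$, then use $|\operatorname{Tr}(\alpha\beta\gamma)|\le\|\alpha\|_{HS}\|\beta\|_{HS}\|\gamma\|_{HS}$:
$$\begin{aligned}T(f_1,f_2,f_3)&\le C\sum_{s_1,s_2,s_3}(\min_i s_i)^2\sum_{u,v,w}\|f^{s_1}_{1,uv}\|_2\|f^{s_2}_{2,vw}\|_2\|f^{s_3}_{3,wu}\|_2\\&\le C\sum_{s_1,s_2,s_3}\frac{(\min_i s_i)^2\,\ell^{3/2}}{(s_1s_2s_3)^{1/2}}\prod_i\|f_i\|_2\ \le\ C\ell^2\prod_i\|f_i\|_2 .\end{aligned}$$

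*Step 4.* We may assume that $f$ is nonnegative and symmetric. Step 3 gives $\|f^{*2n}\|_2\le C(n\ell)^2\|f^{*n}\|_2^2$. Iterating along the powers of two, we get $\|f\|=\lim_n\|f^{*n}\|_2^{1/n}\le C\ell^2\|f\|_2$. □

3.2. *Gates.* A *gate* is a pair $z=(\bar z,\varepsilon)\in\Gamma\times\{\pm1\}$. Its axis is $Y_z=\bar zE$. Its *height function* is defined by $h_z(x)=\varepsilon k$ when $\pi_{Y_z}(x)=\bar zg^k$. The group $\Gamma$ acts freely on the gates, with two orbits.

LEMMA 3.2. *There is $K_0$ such that the following holds. If $h_z(x)\le-K_0$ and $h_z(y)\ge K_0$, then $\bar z$ is between $x$ and $y$. Any two points of $\{h_z\ge K_0\}$ are joined by a path in $\{h_z>0\}$.*

PROOF. Betweenness in $\mathcal C(S)$ follows from (P1) and hyperbolicity. Let $U$ be a proper domain. By symmetry, assume that $\partial U$ projects to the axis at a nonnegative height. Let $w\in Y_z$ have height $-\lfloor K_0/2\rfloor$. For $K_0$ large, a geodesic of $\mathcal C(S)$ from $x$ to $w$ stays far from $\partial U$. So $d_U(x,w)\le C$ by (F2), and $d_U(x,\bar z)$ is bounded.

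For the second claim, join each point to its projection by a path as in (F1). The height varies by a bounded amount along such a path. Then follow the axis. □

Fix an even integer $K\ge2K_0+10\theta$, and set
$$\mathcal Y(x,y)=\{Y: d_Y(x,y)\ge2K\},\qquad p(x,y)=\#\mathcal Y(x,y),\qquad D_j=\{x:p(1,x)\le j\}.$$

LEMMA 3.3. (i) *The axes with $d_Y(x,y)>2\theta$ are totally ordered by the rule: $Y<W$ if $\pi_Y(W)=\pi_Y(y)$ and $\pi_W(Y)=\pi_W(x)$.*

(ii) *For any $w$, all but at most two $Y\in\mathcal Y(x,y)$ satisfy $\pi_Y(w)\in\{\pi_Y(x),\pi_Y(y)\}$. In particular,*
$$p(x,y)\le p(x,w)+p(w,y)+2.\tag{6}$$

(iii) *Let $\mathcal Y(x,y)=\{Y_1<\dots<Y_j\}$. Set $w_0=x$, $w_{j+1}=y$, and choose $w_i\in Y_i$. For $i<k$, the set $\mathcal Y(w_i,w_k)$ consists of $Y_{i+1},\dots,Y_{k-1}$ and possibly $Y_i$ and $Y_k$.*

PROOF. (i) One of $d_Y(x,W)$ and $d_Y(y,W)$ exceeds $\theta$. In the first case, (P2) gives $\pi_W(x)=\pi_W(Y)$. Then $d_W(y,Y)>\theta$, so $\pi_Y(y)=\pi_Y(W)$ and $Y<W$. The second case gives $W<Y$. If $Y<W<W'$, then $d_W(Y,W')>\theta$, so $\pi_Y(W')=\pi_Y(W)=\pi_Y(y)$ and $Y<W'$.

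(ii) Suppose that $Y<W<W'$ are three exceptions. One of $d_W(w,Y)$ and $d_W(w,W')$ exceeds $\theta$. So $\pi_Y(w)=\pi_Y(y)$ or $\pi_{W'}(w)=\pi_{W'}(x)$, a contradiction.

(iii) The intermediate axes belong to $\mathcal Y(w_i,w_k)$ by (i). Conversely, let $W\in\mathcal Y(w_i,w_k)$ be different from $Y_i$ and $Y_k$. If $i\ge1$, then (P2) gives $\pi_{Y_i}(W)=\pi_{Y_i}(w_k)=\pi_{Y_i}(y)$, and then $\pi_W(x)=\pi_W(w_i)$. Similarly $\pi_W(y)=\pi_W(w_k)$. Thus $W$ belongs to $\mathcal Y(x,y)$ and lies between $Y_i$ and $Y_k$. □

By (P3) and (6), $p(x,\cdot)$ changes by at most $2$ along an edge. Define
$$z^-=\{h_z=-K\},\qquad z^+=\{h_z\ge K\}.$$
We say that $z$ is a *gate of* $(x,y)$ if $x\in z^-$ and $y\in z^+$. Each axis of $\mathcal Y(x,y)$ carries exactly one gate of $(x,y)$.

Write $z\prec z'$ if $Y_z\ne Y_{z'}$, $Y_{z'}\subset z^+$ and $Y_z\subset z'^-$. In this case (P2) gives
$$h_{z'}(y)>-K+\theta\ \Rightarrow\ y\in z^+,\qquad\quad h_z(x)<K-\theta\ \Rightarrow\ x\in z'^- .\tag{7}$$
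Let $z$ be a gate of $(x,y)$. By (7) and Lemma 3.3, the later gates of $(x,y)$ are exactly the $z'\succ z$ with $y\in z'^+$. The earlier ones are exactly the $z'\prec z$ with $x\in z'^-$. In particular, the rank of $z$ among the gates of $(x,y)$ does not depend on $y\in z^+$.

Write $z\lessdot z'$ if $z\prec z'$ and no gate lies strictly in between. Let $\mathcal Z_1$ be the set of gates of rank one seen from $x=1$. Sorting the points according to their next gate, we get
$$z^+=z^0\sqcup\bigsqcup_{z\lessdot z'}z'^+,\qquad \Gamma=D_0\sqcup\bigsqcup_{z\in\mathcal Z_1}z^+,\tag{8}$$
where $z^0$ is the set of points of $z^+$ with no gate after $z$. By Lemma 3.3(iii), $p(\bar z,\bar z')\le2$ for $z\lessdot z'$, $p(\bar z,y)\le2$ for $y\in z^0$, and $p(1,\bar z)\le2$ for $z\in\mathcal Z_1$.

Every gate $z$ has successors for $\lessdot$ in both orbits. Indeed, fix $k\notin E$. For $n$ large, the axis $\bar zg^{\varepsilon n}kE$ lies in $z^+$ and carries a gate $\succ z$, so $z$ has a successor $z'$. The axis of $z'$ carries a second successor, with the opposite sign.

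A *node* is a gate or a point of $\Gamma$. For a point $x$, set $\bar x=x$ and $x^+=\{x\}$. To a triangle $(x_1,x_2,x_3)$ we associate three nodes. For $\{i,j,k\}=\{1,2,3\}$, let $z_i$ be the first gate common to $(x_j,x_i)$ and $(x_k,x_i)$, and let $z_i=x_i$ if there is no such gate. Let $\mathcal T$ be the set of triples obtained in this way.

LEMMA 3.4. *The sets $z_1^+\times z_2^+\times z_3^+$, for $(z_1,z_2,z_3)\in\mathcal T$, partition $\Gamma^3$. For such a triple and $i\ne j$, we have $p(\bar z_i,\bar z_j)\le4$, and $\bar z_j\in z_i^-$ if $z_i$ is a gate. Distinct gates of the triple have distinct axes. Some triples of $\mathcal T$ consist of three gates.*

PROOF. Let $z_1$ be a gate, and replace $x_1$ by $x_1'\in z_1^+$. The axis $Y_{z_1}$ still carries $z_1$ and no other common gate. Let $W$ be another axis. If $h_{z_1}(W)<K-\theta$, then $\pi_W(x_1')=\pi_W(x_1)$ by (P2). Otherwise $\pi_W(x_2)=\pi_W(x_3)=\pi_W(Y_{z_1})$, so $W$ can only carry a common gate for $i=1$, and that gate comes after $z_1$. Thus the triple is unchanged, which proves the first claim.

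Suppose that $z_1$ and $z_2$ are gates. Their axes are distinct, since $x_2$ and $x_3$ have the same projection to $Y_{z_1}$ but not to $Y_{z_2}$. If $Y_{z_2}<Y_{z_1}$ in $\mathcal Y(x_1,x_2)$, then $d_{Y_{z_1}}(x_3,Y_{z_2})\ge2K$. By (P2), $x_3$ and $x_2$ would then have the same projection to $Y_{z_2}$, which is false. So $Y_{z_1}<Y_{z_2}$, and this gives $\bar z_2\in z_1^-$. If $z_2$ is a point, then $\bar z_2\in z_1^-$ by definition.

An axis of $\mathcal Y(x_1,x_2)$ lying strictly between the nodes $z_1$ and $z_2$ carries no common gate. It is therefore one of the two exceptions in Lemma 3.3(ii), with $w=x_3$. Lemma 3.3(iii) gives $p(\bar z_1,\bar z_2)\le4$.

For the last claim, take $x_i=k_ig^nkg^n$, with three distinct axes $k_iE$, with $k\notin E$ and $n$ large. By (P2), the axis of $x_i$ carries a common gate. □

For a gate $z$, let $V_z$ be the connected component of $\{h_z>0\}$ which contains $z^+$; see Lemma 3.2. The *barrier* $A_z$ is the set of neighbors of $V_z$ outside $V_z$. For a point $x$, set $A_x=\{x\}$.

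Let $a\in A_z$. Then $-\theta<h_z(a)\le0$, and $a$ has a neighbor with a different projection to $Y_z$. By (P2) and (P3), this forces
$$d_W(a,\bar z)\le2\theta\quad\text{for every axis }W.\tag{9}$$

Call two nodes $z,z'$ *separated* if $|h_z(\bar z')|\ge K$ whenever $z$ is a gate, $|h_{z'}(\bar z)|\ge K$ whenever $z'$ is a gate, and their axes are distinct when both are gates.

LEMMA 3.5. *Let $z,z'$ be separated, $a\in A_z$ and $a'\in A_{z'}$. Then $h_z(a')=h_z(\bar z')$ if $z$ is a gate, and*
$$|p(a,a')-p(\bar z,\bar z')|\le4,\qquad d(\bar z,\bar z')\le C(1+d(a,a')).$$
*A given pair $(a,a')$ arises in this way from at most $C$ separated pairs.*

PROOF. The first claim follows from (P2), and the second from (6) and (9). Let $z$ be a gate. The point $w\in Y_z$ at height $\pm K/2$, on the side of $a'$, is between $a$ and $a'$. By (4), $\bar z\approx m(a,a',w)$, and this centroid is within $C(1+d(a,a'))$ of $m(a,a,w)\approx a$. The same holds for $\bar z'$, which gives the third claim. Finally, by (9), $Y_z$ is the first axis with $d_Y(a,a')>2\theta$, and $\bar z$ is within $\theta$ of the projection of $a$ along it. The same holds for $z'$. □

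The last lemma provides the weights for step (C). Let $z$ be either the point $1$ or a gate with $1\in z^-$. Set $O_z=\{1\}$ in the first case and $O_z=\Gamma\setminus z^+$ in the second. Call an edge *$z$-shallow* if one of its endpoints $y$ satisfies $p(\bar z,y)\le5$. Let $f_z(x)$ be the least number of $z$-shallow edges on a path from $O_z$ to $x$.

LEMMA 3.6. *Let $z_1\prec\dots\prec z_j$ be the gates of $(1,x)$, and set $z_0=1$. Then $|x|\le C(j+1)(1+\max_i f_{z_i}(x))$.*

PROOF. Set $w_i=\bar z_i$ and $w_{j+1}=x$. It suffices to show that $d(w,w')\le C(1+f_z(x))$ in two cases:

- $z=z_i$ and $(w,w')=(w_{i+1},w_{i+2})$, for $0\le i<j$;
- $z=z_0$ and $(w,w')=(w_0,w_1)$.

Consider the coarsely Lipschitz map $R(y)=m(w,w',y)$. For $y\in O_z$, either $y=w$, or $h_{z_{i+1}}(y)\le-K+\theta$ by (7). So $R(y)\approx w$ by Lemma 3.2 and (4). Similarly $R(x)\approx w'$.

It remains to show that $R$ is constant, up to a bounded error, along any path without $z$-shallow edges. Let $y$ be a vertex of such a path, and let $\zeta$ be the fifth gate of $(\bar z,y)$. There is a sixth gate, so by (7) all neighbors of $y$ lie in $\zeta^+$. Hence $\zeta$ is the same for all vertices of the path.

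By Lemma 3.3(iii), $p(\bar z,w)$ and $p(\bar z,w')$ are at most $3$. So (7) forces $h_\zeta(w),h_\zeta(w')\le-K+\theta$. By Lemma 3.2 and (4), $R(y)\approx m(w,w',\bar\zeta)$ all along the path. □

**4. Random walk on $B_4$.** Let $P_0$ be the Markov operator of $(\Gamma,\mu)$, and let $\rho=\|P_0\|$. For $\lambda>\rho$, the Green function is
$$G_\lambda=(\lambda-P_0)^{-1}=\sum_{n\ge0}\lambda^{-n-1}\mu^{*n}.$$
Since $\Gamma$ is nonamenable, it increases to a finite kernel $G_*$ as $\lambda\downarrow\rho$ [28, Theorem 7.8]. Let $\omega$ be the operator of multiplication by $e^{-p(1,x)}$.

4.1. *Statements of the results.* In the asymptotics below, $n$ tends to infinity along the multiples of the period of the walk, which is $1$ or $2$.

THEOREM 4.1. *Let $\nu$ be a symmetric probability on $B_4$ with finite generating support. Let $(X_n)_n$ be the associated random walk and $\rho$ its spectral radius. There exist $C,v>0$ such that, uniformly in $k\in\mathbb Z$,*
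$$\rho^{-n}n^2\,\mathbb P(X_n=\Delta^{2k})=C\exp\Big(-\frac{k^2}{vn}\Big)+o(1).$$
*In particular,* (1) *holds.*

THEOREM 4.2. *Let $\Gamma$ be a finite index subgroup of the mapping class group of the five-punctured sphere, for instance $B_4/Z$. For every symmetric probability $\mu$ on $\Gamma$ with finite generating support, there exists $C>0$ such that $\mu^{*n}(1)\sim C\rho^nn^{-3/2}$.*

If the period is $2$, we replace the step distribution by its convolution square. The latter is aperiodic on the subgroup of index two which it generates. In $B_N$, this is the subgroup of braids with even exponent sum, and it contains $Z$. So from now on the walks are aperiodic, and $(\Gamma,\mu)$ denotes the quotient by $Z$ when we deal with braids. Both theorems then follow from the next two.

THEOREM 4.3. *If $N=4$, then*
$$\sup_{\lambda>\rho}\|\omega G_\lambda\omega\|<\infty.\tag{10}$$

THEOREM 4.4. *Let $N\ge4$ and assume* (10). *Then the conclusion of Theorem* 4.2 *holds for $(\Gamma,\mu)$. If $\mu$ is the image of a symmetric, finitely supported, generating and aperiodic probability $\nu$ on $B_N$, or on its subgroup of index two, then the conclusion of Theorem* 4.1 *holds for $\nu$.*

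To keep track of the center, let $\chi(b)$ be the exponent sum of the braid $b$ divided by $N(N-1)$, so that $\chi(\Delta^2)=1$. Define the Hermitian kernel $P_t$ on $\Gamma$ by
$$P_t(1,x)=\sum_{b\,:\,bZ=x}\nu(b)e^{it\chi(b)}.$$
Then $|P_t|\le P_0$, and
$$P_t^n(1,1)=\sum_{k\in\mathbb Z}\mathbb P(X_n=\Delta^{2k})e^{ikt}.\tag{11}$$
Let $\rho_t$ be the top of the spectrum of $P_t$. For the statements on $(\Gamma,\mu)$ alone, take $t=0$ throughout.

LEMMA 4.5. *We have $\|P_t\|\le\rho-ct^2$ for $|t|\le\pi$, and $P_t\ge-\rho+c$ for small $t$. Moreover, $\rho-\rho_t\sim\sigma^2t^2$ as $t\to0$, for some $\sigma>0$.*

PROOF. Choose an odd $n$ such that $X_n$ takes the values $1$ and $\Delta^2$ with positive probability. For $0\le a\le P_0^n(1,1)$, the kernel $P_0^n-a\,\mathrm{Id}$ is nonnegative. So its norm is the top of its spectrum, namely $\rho^n-a$. This gives $P_0^n\ge-\rho^n+2a$, hence the second claim. By (11), $|P_t^n|\le P_0^n-ct^2\,\mathrm{Id}$ entrywise, hence the first.

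Set $s(t)=\rho-\rho_t$, an even continuous function. For a unit vector $u=|u|e^{i\phi}$,
$$\rho-\langle P_tu,u\rangle=\rho-\langle P_0|u|,|u|\rangle+\sum_{x,b}\nu(b)|u(x)||u(xb)|\big(1-\cos(t\chi(b)+\phi(xb)-\phi(x))\big).$$
Taking $\phi=0$ gives $s(t)\le Ct^2$. Replace $(t,\phi)$ by $(kt,k\phi)$ and use $1-\cos k\alpha\le k^2(1-\cos\alpha)$. This gives $s(kt)\le k^2s(t)$ for all integers $k\ge1$. With $k=\lfloor t_0/t\rfloor$, we obtain $\liminf_{t\downarrow0}s(t)/t^2\ge s(t_0)/t_0^2$ for every $t_0>0$. So $s(t)/t^2$ converges to its supremum, which is finite and positive. □

4.2. *Proof of Theorem* 4.3. The first two lemmas hold for all $N\ge4$.

LEMMA 4.6. *We have $\sum_{x\in D_j}G_*(x)^2\le C2^j$ for all $j\ge0$.*

PROOF. Let $h$ be the height function of the gate $(1,+1)$, and fix $k\notin E$. By (P2), if $|h(x)|$ is large, then $h(kx)=h(k)$. Apply this on both sides, using (P3). We find a constant $\theta_1$ and, for each $x$, an element $\tilde x=uxv^{-1}$ with $u,v\in\{1,k\}$ and $|h(\tilde x)|,|h(\tilde x^{-1})|\le\theta_1$. Discarding finitely many $x$, we have $\tilde x\notin E$.

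Set $\gamma=g^{2K+2\theta_1}$. For $x_1,\dots,x_n\in D_j$ not discarded, put
$$a_0=1,\qquad a_i=\gamma\tilde x_1\cdots\gamma\tilde x_i,\qquad w=a_n\gamma,\qquad Y_i=a_iE.$$
The projections of $Y_{i-1}$ and $Y_{i+1}$ to $Y_i$ are within $\theta_1$ of $a_i$ and $a_i\gamma$, respectively. By induction and (P2), they coincide with the projections of $1$ and $w$. Hence $Y_0<\dots<Y_n$ belong to $\mathcal Y(1,w)$.

By (6), $p(1,w)\le n(j+C)$. So, given $w$, there are at most $2^{n(j+C)}$ choices for the $Y_i$, and then at most $C^n$ choices for the $x_i$.

Let $\rho<\lambda\le2$. The inequality $G_\lambda(xy)\ge G_\lambda(x)G_\lambda(y)/G_*(1)$ gives $G_\lambda(w)\ge c^n\prod_iG_\lambda(x_i)$. Let $\Sigma$ be the sum of $G_\lambda(x)^2$ over the elements of $D_j$ which were not discarded. Then
$$(c\,2^{-j}\Sigma)^n\le\|G_\lambda\|_2^2<\infty\quad\text{for all }n.$$
So $\Sigma\le C2^j$, and we let $\lambda\downarrow\rho$. □

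Now let $G=(\lambda-P_t)^{-1}$ with $\rho_t<\lambda\le2$, and set $u=G(\cdot,1)$. Let $\psi$ be a bounded real function with $\psi(1)=0$. Since $(\lambda-P_t)u=\delta_1$, we have
$$\begin{aligned}\langle(\lambda-P_t)\psi u,\psi u\rangle&=\tfrac12\operatorname{Re}\sum_{x,y}P_t(x,y)\overline{u(x)}u(y)(\psi(x)-\psi(y))^2\\&\le\sum_x|u(x)|^2\max_{y\sim x}(\psi(x)-\psi(y))^2 .\end{aligned}\tag{12}$$

LEMMA 4.7. *Set $M=\|\omega G\omega\|$, $\ell=1+\sqrt M$ and $r_j(\tau)=C_1(j+1)(j+\tau)\ell$. If the constant $C_1$ is large enough, then for all $\lambda$, $t$, $j\ge0$ and $\tau\ge1$,*
$$\sum_{x\in D_j,\ |x|>r_j(\tau)}|u(x)|^2\le e^{-2\tau}\|\omega u\|_2^2 .$$

PROOF. Let $z$ be the point $1$ or a gate with $1\in z^-$, and set $\omega_z(x)=e^{-p(\bar z,x)}$. By invariance, $\|\omega_zG^{1/2}\|^2=M$. Hence
$$\|\omega_z\varphi\|_2^2\le M\langle(\lambda-P_t)\varphi,\varphi\rangle\quad\text{for all }\varphi\in\ell^2(\Gamma).$$

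Let $L=C_2\ell$, and let $\psi$ be the function $\psi_z=(e^{f_z/L}-e)_+$ truncated at some large level. Along an edge at $x$, it changes by at most $C(\psi(x)+1)/L$. It does not change at all unless $x$ belongs to
$$\Omega_z=\{x: p(\bar z,x)\le7,\ f_z(x)>0\}.$$
By (12),
$$\|\omega_z\psi u\|_2^2\le CML^{-2}\sum_{x\in\Omega_z}(\psi(x)^2+1)|u(x)|^2 .$$
On $\Omega_z$ we have $\omega_z\ge e^{-7}$. So for $C_2$ large, the term in $\psi^2$ is absorbed by the left-hand side. Removing the truncation, we get
$$\|\omega_z\psi_zu\|_2^2\le\sum_{x\in\Omega_z}|u(x)|^2.$$

For a gate $z$, we have $\Omega_z\subset z^+$. So the sets $\Omega_z$, for the gates of a given rank $i$, are disjoint. They lie in $D_{i+10}$ by (6) and Lemma 3.3(iii). Summing over $z=1$ and over the gates of rank at most $j$ gives
$$\sum_z\|\omega_z\psi_zu\|_2^2\le(j+1)e^{2(j+10)}\|\omega u\|_2^2 .$$

Finally, let $x\in D_j$ with $|x|>r_j(\tau)$. By Lemma 3.6, one of these nodes $z$ is $1$ or a gate of $(1,x)$ and satisfies $f_z(x)\ge cC_1(j+\tau)L$. It also satisfies $\omega_z(x)\ge e^{-j-2}$. The claim follows for $C_1$ large. □

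By (6), $\omega(x)\omega(y)\le e^{2-p(x,y)}$. So any invariant kernel $f$ satisfies
$$\|\omega f\omega\|\le\sum_{j\ge0}e^{2-j}\,\big\||f|\mathbf 1_{D_j}\big\| .\tag{13}$$

Now let $N=4$, $t=0$ and $\lambda>\rho$. Set $\varepsilon_j(s)=\|G_*\mathbf 1_{D_j\cap\{|x|>s\}}\|_2$. By Lemma 4.6, $\varepsilon_j(s)\le C2^{j/2}$ and $\varepsilon_j(s)\to0$ as $s\to\infty$. The same lemma shows that $\|\omega u\|_2$ is bounded.

Fix integers $s,\tau_0\ge1$, and split $G\mathbf 1_{D_j}$ according to the ranges
$$|x|\le s,\qquad s<|x|\le r_j(\tau_0),\qquad r_j(\tau)<|x|\le r_j(\tau+1)\quad(\tau\ge\tau_0).$$
Apply Proposition 3.1 to each piece, using Lemma 4.7 for the last ones. By (13),
$$M\le Cs^2+C\ell^2\Big[\sum_je^{-j}(j+\tau_0)^4\varepsilon_j(s)+\sum_{\tau\ge\tau_0}\tau^2e^{-\tau}\Big].$$
Choose $\tau_0$, and then $s$, so that the coefficient of $\ell^2$ is at most $1/4$. These choices do not depend on $\lambda$. Since $\ell^2\le2+2M$, we obtain $M\le2Cs^2+1$. This proves Theorem 4.3. □

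4.3. *Proof of Theorem* 4.4. Assume (10). Call a sequence of pairs $(\lambda,t)\to(\rho,0)$ *admissible* if $\lambda>\rho_t$ and, for some fixed $\delta\in(0,1)$,
$$\lambda-\rho_t\ge\delta(\rho-\rho_t).$$
Values $\lambda<\rho$ are allowed. Limits below are taken along an admissible sequence, with $G=(\lambda-P_t)^{-1}$. A subscript $*$ marks the object built from $G_*$.

LEMMA 4.8. *We have $\|\omega(G-G_*)\omega\|\to0$. Moreover, for all $j$ and $s$, the function $(1+|\cdot|)^sG\mathbf 1_{D_j}$ converges to $(1+|\cdot|)^sG_*\mathbf 1_{D_j}$ in $\ell^2(\Gamma)$.*

PROOF. By (10) and Lemmas 4.6 and 4.7,
$$\|(1+|\cdot|)^sG_*\mathbf 1_{D_j}\|_2\le C_s(j+1)^{2s}2^{j/2}.$$
If $\lambda\ge\rho$, the Neumann series shows that $|G|\le G_*$ and that $G\to G_*$ pointwise. The first claim then follows from (3), (13) and dominated convergence.

Suppose that $\lambda=\rho-\eta$ with $\eta>0$. By the spectral theorem and admissibility,
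$$0\le G-(\rho-P_t)^{-1}\le(1+2/\delta)\big[(\rho-P_t)^{-1}-(\rho+\eta-P_t)^{-1}\big].$$
This reduces the first claim to the previous case.

The first claim gives convergence in $\ell^2(D_j)$. It also shows that $M$ and $\|\omega u\|_2\le M$ are bounded. Lemma 4.7 then gives uniform exponential tails on $D_j$, and the second claim follows. □

For nodes $z,z'$, let $G_{zz'}$ be the restriction of $G$ to $A_z\times A_{z'}$. By Lemma 3.5, for any invariant kernel $f$,
$$\sum_{\substack{(z,z')/\Gamma\text{ separated}\\p(\bar z,\bar z')\le4}}(1+d(\bar z,\bar z'))^{s}\,\|f_{zz'}\|_{HS}^2\le C_s\sum_{x\in D_8}(1+|x|)^s|f(x)|^2 .\tag{14}$$
Set $\Phi(z,z')=\|G_{zz'}\|_{HS}$ for the pairs occurring in (14), and $\Phi=0$ otherwise. The nodes form three free orbits, so $\Phi$ is a $3\times3$ matrix of invariant kernels, to which (2) and (3) apply. By (14) and Lemma 4.8, $\Phi\to\Phi_*$ both in $\ell^2$ and in operator norm. Likewise, the kernel $\|(G-G_*)_{zz'}\|_{HS}$ on these pairs tends to $0$ in both norms.

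*Factorization.* Let $z$ be a gate. Since $G\ge1/3$ as an operator, $G_{zz}$ is invertible and $\|G_{zz}^{-1}\|\le3$. By (9) and Lemma 4.8, $G_{zz}$ converges in operator norm. For $y\in V_z$, define the row vector
$$F_z(y)=G(y,\cdot)|_{A_z}\,G_{zz}^{-1}\in\ell^2(A_z).$$
For a point $x$, set $F_x(x)=1$.

For $x\notin V_z$, the function $G(\cdot,x)$ solves $(\lambda-P_t)G(\cdot,x)=0$ on $V_z$. The compression of $\lambda-P_t$ to $V_z$ is invertible. So the values of this function on $V_z$ are a linear function of its values on $A_z$, and this linear function does not depend on $x$. Taking $x\in A_z$ identifies it with $F_z$:
$$G(y,x)=\sum_{a\in A_z}F_z(y)(a)\,G(a,x),\qquad y\in V_z,\ x\notin V_z.\tag{15}$$
For $t=0$, $F_z(y)(a)$ is the generating function of the paths from $y$ which first leave $V_z$ at $a$. It increases as $\lambda\downarrow\rho$. Since $V_z$ is connected, all entries of $F_{z,*}(y)$ are positive.

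If $z\prec z'$, then $V_{z'}\cup A_{z'}\subset V_z$ by (7). So (15) gives
$$F_z(y)=F_{z'}(y)\,\Theta_{z'z}\quad(y\in z'^+),\qquad\text{where }\Theta_{z'z}=G_{z'z}G_{zz}^{-1}.\tag{16}$$
If $(z_1,z_2,z_3)\in\mathcal T$ and $x_i\in z_i^+$, we may apply (15) twice, by Lemmas 3.4 and 3.5:
$$G(x_i,x_j)=F_{z_i}(x_i)\,G_{z_iz_j}\,F_{z_j}(x_j)^*,\qquad i\ne j.\tag{17}$$

The two quantities of interest are
$$I=G^2(1,1)=\|G\|_2^2,\qquad J=G^3(1,1).$$

PROPOSITION 4.9. *There are constants $C_3,\kappa\in(0,\infty)$, independent of $\delta$ and of the admissible sequence, such that*
$$\limsup\frac{I^{-2}}{\lambda-\rho_t}\le C_3,\qquad\quad \frac J{I^3}\to\kappa .$$

PROOF. *The first claim.* Note that $\|G\|=(\lambda-\rho_t)^{-1}\to\infty$. Set $L=C_4\|G\|^{1/2}$. Apply (12) to a truncation of $\psi=e^{p(1,\cdot)/L}-1$, together with the inequality $\|\varphi\|_2^2\le\|G\|\langle(\lambda-P_t)\varphi,\varphi\rangle$. For $C_4$ large, we get
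$$\sum_xe^{2p(1,x)/L}|G(x)|^2\le CI.$$
By Lemma 3.5, it follows that for every gate $z$,
$$\sum_{y\in z^+}e^{2p(\bar z,y)/L}\|F_z(y)\|^2\le CI.\tag{18}$$

Let $f\ge0$ be an invariant kernel. For a gate $z$ and a point $x$, set
$$\tilde f(x,z)=\mathbf 1_{\{x\in z^-\}}\sum_{y\in z^+}\|F_z(y)\|f(x,y).$$
When $z$ is a point, set $\tilde f(x,z)=f(x,z)$. By Lemma 3.3(iii), the sum of $e^{-2p(\bar z,y)/L}$ over the gates $z$ of $(x,y)$ is at most $CL$. So Cauchy–Schwarz and (18) give $\|\tilde f\|_2^2\le C(1+LI)\|f\|_2^2$.

Sort the triangles $(x_1,x_2,x_3)$ according to their nodes $z_1,z_2$, and bound $|G(x_1,x_2)|$ by (17). By (2),
$$T(|G|,f_2,f_3)\le C\|\Phi\|(1+LI)\|f_2\|_2\|f_3\|_2 .$$
Thus the kernel $|G|$ is a bounded operator, and
$$\|G\|\le C\|\Phi\|(1+C_4\|G\|^{1/2}I).$$
Since $\|\Phi\|\to\|\Phi_*\|$, the first claim follows. In particular, $I\to\infty$.

*The renewal equation.* For a node $z$, define the operator
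$$Q_z=\sum_{y\in z^+}F_z(y)^*F_z(y)\quad\text{on }\ell^2(A_z).$$
It equals $1$ if $z$ is a point. For a gate, its trace is at most $CI$ by (18).

Let $\mathcal H$ be the Hilbert space of $\Gamma$-invariant families of Hilbert–Schmidt operators on the spaces $\ell^2(A_z)$, indexed by the gates. By (8) and (16), the family $Q\in\mathcal H$ satisfies
$$Q=Q^0+\mathcal LQ,\qquad(\mathcal LQ)_z=\sum_{z\lessdot z'}\Theta_{z'z}^*\,Q_{z'}\,\Theta_{z'z}.\tag{19}$$
Here $Q^0$ is the contribution of $z^0$, and it stays bounded by (14). Similarly, (8) and (15) give
$$I=\sum_{x\in D_0}|G(x)|^2+\Lambda(Q),\qquad\Lambda(Q)=\sum_{z\in\mathcal Z_1}G_{z1}^*\,Q_z\,G_{z1}.\tag{20}$$

By (14), $\sum_{z\lessdot z'}\|\Theta_{z'z}\|_{HS}^2$ is finite. So $\mathcal L$ is a norm convergent sum of compact operators. Moreover, $\mathcal L\to\mathcal L_*$ and $\Lambda\to\Lambda_*$ in norm.

Every gate has successors in both orbits, and all entries of $\Theta_{z'z,*}$ are positive. So the compact operator $\mathcal L_*$ has a matrix with positive entries. By the Perron–Frobenius–Jentzsch theorem [25, Chapter V], its spectral radius is a simple eigenvalue with a positive eigenvector, and no other eigenvalue has a nonnegative eigenvector.

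The sequence $Q/I$ is bounded, and $Q/I-\mathcal L_*(Q/I)\to0$ by (19). Hence it is relatively compact. Each limit point is fixed by $\mathcal L_*$, and $\Lambda_*$ takes the value $1$ on it by (20). For $t=0$ and $\lambda\downarrow\rho$, the limit points are nonnegative. So $1$ is the simple leading eigenvalue of $\mathcal L_*$. It follows that, along every admissible sequence, $Q/I$ converges to the same positive eigenvector $Q_*$.

*The second claim.* Expand $J$ as a sum over triangles. This sum converges absolutely, because $|G|$ is a bounded operator. Lemma 3.4 and (17) give
$$J=\sum_{\mathcal T/\Gamma}\operatorname{Tr}\big(Q_{z_1}G_{z_1z_2}Q_{z_2}G_{z_2z_3}Q_{z_3}G_{z_3z_1}\big).\tag{21}$$
Each trace is at most the product of the six Hilbert–Schmidt norms. Moreover, by (2),
$$\sum_{\mathcal T/\Gamma}\Phi(z_1,z_2)\Phi(z_2,z_3)\Phi(z_3,z_1)\le C\|\Phi\|\,\|\Phi\|_2^2\le C.$$
So the triples which contain a point contribute $O(I^2)$.

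Apply the same bound to differences, replacing one factor at a time. It shows that $J/I^3$ converges to the sum in (21) restricted to triples of gates, with $Q_*$ and $G_*$ in place of $Q$ and $G$. This limit $\kappa$ is finite. It is positive by the last claim of Lemma 3.4. □

*From the Green function to the return probabilities.* For fixed $t$, we have $dI/d\lambda=-2J$, and so $d(I^{-2})/d\lambda=4J/I^3$. Fix $w\in\mathbb R$ and $a>0$, and take $t=w/\sqrt n$. Integrate from $\rho_t+\delta(\rho-\rho_t)$ to $\rho+a/n$.

Proposition 4.9 holds along every admissible sequence, so $J/I^3\to\kappa$ uniformly on this interval. At the lower end, $I^{-2}\le2C_3\delta(\rho-\rho_t)$ for $n$ large; if $w=0$, read this as $I^{-2}\to0$ when $\lambda\downarrow\rho$. Let $n\to\infty$ and then $\delta\to0$. With Lemma 4.5, we obtain
$$n^{-1/2}\,I\big|_{\lambda=\rho+a/n}\longrightarrow\big(4\kappa(a+\sigma^2w^2)\big)^{-1/2}.\tag{22}$$

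Let $m_n$ be $n^{3/2}$ times the spectral measure of $n(\rho-P_t)$ at the vector $\delta_1$. The left-hand side of (22) is $\int(a+x)^{-2}dm_n(x)$. The right-hand side is $\int(a+x)^{-2}dm_\infty(x)$, where
$$dm_\infty(x)=\frac1{\pi\sqrt\kappa}\,(x-\sigma^2w^2)_+^{1/2}\,dx .$$
This holds for all $a>0$. By uniqueness of the Stieltjes transform, $(1+x)^{-2}dm_n$ converges weakly to $(1+x)^{-2}dm_\infty$ on $[0,\infty]$.

By Lemma 4.5, the spectrum of $P_t$ stays away from $-\rho$. Hence $(1+x)^2\big[(1-x/(n\rho))^n-e^{-x/\rho}\big]$ tends to $0$ uniformly on the support of $m_n$. Therefore,
$$\rho^{-n}n^{3/2}P^n_{w/\sqrt n}(1,1)\longrightarrow\int e^{-x/\rho}\,dm_\infty(x)=\frac{\rho^{3/2}}{2\sqrt{\pi\kappa}}\,e^{-\sigma^2w^2/\rho}.\tag{23}$$
The case $w=0$ is the conclusion of Theorem 4.2.

Finally, set $h=\lfloor n/4\rfloor$. By Lemma 4.5 and the case $w=0$, for $|t|\le\pi$,
$$|P_t^n(1,1)|\le\|P_t\|^{n-2h}P_0^{2h}(1,1)\le C\rho^nn^{-3/2}e^{-cnt^2}.$$
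So (23) holds in $L^1(dw)$, once the left-hand side is restricted to $|w|\le\pi\sqrt n$. Fourier inversion in (11) gives, uniformly in $k$,
$$\rho^{-n}n^2\,\mathbb P(X_n=\Delta^{2k})=\frac{\rho^2}{4\pi\sigma\sqrt\kappa}\exp\Big(-\frac{\rho k^2}{4\sigma^2n}\Big)+o(1).$$
In particular, $\rho$ is also the spectral radius of $\nu$. This completes the proof of Theorem 4.4, and with it the proofs of Theorems 4.1 and 4.2. □

REMARK 4.10. The coefficients of an algebraic series cannot be equivalent to $C\rho^nn^{-2}$ [16]. So the series $\sum_n\mathbb P(X_n=1)z^n$ is transcendental for every walk in Theorem 4.1. In particular, the series counting the words which represent the trivial braid is transcendental for every finite symmetric generating set of $B_4$.

**5. Other Artin groups.** The Artin groups of affine types $\widetilde A_2$ and $\widetilde C_2$ are finite index subgroups of the mapping class group of the five-punctured sphere [11]. By Theorem 4.2, every symmetric, finitely supported and generating random walk on these groups has the exponent $3/2$.

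For the braid groups $B_N$ with $N\ge5$, Theorem 4.4 leaves only the inequality (10) to be checked. Our proof of (10) balances the decay length $\sqrt M$ of Lemma 4.7 against the exponent $2$ of Proposition 3.1, with nothing to spare. For $N\ge5$, the group $B_N/Z$ contains undistorted copies of $\mathbb Z\times F_2\times F_2$, so Proposition 3.1 is false there.

By analogy with [10], we expect (10) to fail for some walks concentrated near such a subgroup, but we have not proved this. We do not know whether (10) holds for the simple random walk on the Artin generators when $N\ge5$.
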